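\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Ss}{{\mathbb S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cE}{{\cal E}}
\newcommand{\ex}{{\rm e}}
\newcommand{\eps}{\epsilon}
\newcommand{\ffi}{\varphi}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\AGM}{\operatorname{AGM}}
\newcommand{\ep}{\hfill{\vrule height 8pt width 6pt depth 0pt}\medskip}
\newcommand{\pf}{\noindent{\bf Proof:}\ \ }

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
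\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}
\title{The Spectral Diagram of\\ Random Quantum Walks on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We locate exactly the localization-delocalization transition of Quantum Walks on trees with independent uniform random phases, for any number of channels per edge. Each coin determines weights, given by finite dimensional integrals. On a homogeneous or periodic tree, and for all indecomposable coins, the spectrum is almost surely purely absolutely continuous if the Perron eigenvalue $\Lambda$ of the matrix of weights exceeds one. It is pure point if $\Lambda\leq 1$, the critical case included. The motion is ballistic in the first case and dynamically localized in the second. On an arbitrary tree carrying finitely many such coins, the spectrum is always of pure type, and the threshold for absolute continuity is given by a weighted branching number. For a network model with tunneling amplitude $\tau$ on a tree $\cT_0$, the threshold is $\tau\br(\cT_0)=\AGM(1,\tau)$. On suitable trees, an interval of couplings with purely singular continuous spectrum separates the two phases.
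\end{abstract}

\section{Introduction}

A Quantum Walk, or QW, moves a particle along the edges of a graph in discrete time. At each vertex a unitary matrix, the coin, distributes the incoming amplitudes among the outgoing edges. Such walks are used in quantum algorithms and as effective models of wave transport, a well known example being the network model of the quantum Hall effect \cite{CC}; see \cite{J} for the general framework. Static disorder is described by an independent random phase on each oriented edge, and the basic question is for which coins the disorder traps the particle.

On homogeneous trees, Hamza and Joye \cite{HJ} proved that the spectrum is pure point for coins near certain permutation matrices and absolutely continuous near others. They also analyzed special families of coins in degrees three and four. A transition therefore takes place, but for a general coin the spectral type was not known. The assignment of a spectral type to each coin is called the spectral diagram. The corresponding walks without disorder on the rooted binary tree were studied by Joye and Marin \cite{JM}.
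\medskip

In this paper we determine the spectral diagram when the phases are uniformly distributed. Each edge may carry $N$ channels, the phases then being Haar distributed in $U(N)$.

For periodic trees, which include the trees of \cite{HJ,JM} and are described in Section 2, the answer is given by one number $\Lambda$. It is the Perron eigenvalue of a finite matrix whose entries, defined in Section 3, are integrals involving a single coin. Theorem \ref{mainper} states that the spectrum is purely absolutely continuous, with ballistic transport, if $\Lambda>1$, and pure point, with dynamical localization, if $\Lambda\leq 1$. No parameter is assumed large or small. The only condition on the coin is that it does not decouple the edges at a vertex. Corollary \ref{corcirc} spells out the result for the circulant coins of \cite{JM}.

The method needs no symmetry of the tree. Theorem \ref{maingen} shows that on an arbitrary tree the spectrum is of pure type. It gives a necessary and sufficient condition for pure point spectrum, and identifies the threshold for absolute continuity with a weighted branching number. This is a quantum counterpart of the theorem of Lyons \cite{L} on percolation and random walks on trees. Corollary \ref{cornet} gives the threshold of a network model in closed form, and a tree on which all three spectral types occur as the coupling varies.

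Two questions are left open. For non-uniform phases we only confine the transition to a window, which closes as their density tends to one (Proposition \ref{nonunif}). On non-periodic trees, we do not decide whether the spectrum is absolutely continuous exactly at the threshold.
\medskip

Much more work has been devoted to the self-adjoint Anderson model on the regular tree. Localization and delocalization in perturbative regimes go back to \cite{AM} and \cite{Kl}. Aizenman and Warzel \cite{AW} gave almost complementary criteria for the two phases, in terms of the decay of the infinite volume Green function. Mobility edges were then established for large degree by Aggarwal and Lopatto \cite{AL}, and located asymptotically at weak disorder by Drogin and Smart \cite{DS}. See \cite{KS,Sh} for several channels, \cite{ABL} for an explicit mobility edge of L\'evy matrices, and \cite{Br} for singular continuous spectrum on sparse trees. For QWs, localization at strong disorder on general graphs was proved in \cite{JSW}. These results do not locate a transition exactly at a given finite degree, nor determine the spectrum of a critical model.

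Random phase networks on the Cayley tree were studied non-rigorously by Shapiro \cite{Sha} and by Chalker and Siak \cite{CS}, who observed that phase randomization makes the distribution of eigenstate amplitudes tractable. The exponent which selects our weights is the one predicted by Abou-Chacra, Anderson and Thouless \cite{AAT}. We make this picture precise by showing that eigenvectors on finite trees are exactly multiplicative cascades. The main step is then a comparison of the nonlinear recursion for reflection matrices with the maximal flow through such a cascade. The estimate of that flow follows Lyons and Pemantle \cite{LP}. The critical case uses a truncation familiar from the boundary case of branching random walks \cite{BK}, and eigenvalues are excluded by spectral averaging as in \cite{SW}.

\section{Random Quantum Walks on Trees}

\subsection{General Trees}

Let $\cT$ be a locally finite tree and $N\geq 1$. The letters $e,h$ denote oriented edges, and $\bar e$ is the reversal of $e$. The Hilbert space is $\cK=\bigoplus_e\cK_e$, with $\cK_e=\C^N$, and $P_e$ is the projection onto $\cK_e$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_2$ for the Hilbert-Schmidt norm and $\Ss$ for the unit circle, equipped with normalized Lebesgue measure.

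The unoriented edges at a vertex $x$ are called its ports. The vertex carries a unitary matrix $S(x)$, made of $N\times N$ blocks $S_{ji}(x)$ indexed by the ports. If $e$ arrives at $x$ through port $i$, the unitary operator $U_0$ maps $v\in\cK_e$ to the vector equal to $S_{ji}(x)v$ on the edge leaving $x$ through port $j$, for every $j$.

\begin{definition}
Let $\zeta_e$ be independent Haar distributed elements of $U(N)$, one for each oriented edge, and let $\D=\bigoplus_e\zeta_e$. The random QW is $U=\D U_0$. We call the $\zeta_e$ phases.
\end{definition}

We say that $S(x)$ is indecomposable if the directed graph on the ports with an arrow $i\to j$ whenever $S_{ji}(x)\neq0$ is strongly connected. Otherwise $S(x)$ is block diagonal, by unitarity, and splitting $x$ into several vertices writes $U$ as a direct sum of walks on subtrees. Except when finite trees are explicitly considered, we assume:
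\begin{quote}
{\bf (H)} The tree is infinite, the matrices $S(x)$ take finitely many values, and they are indecomposable.
\end{quote}

We write $h\geq e$ if some non-backtracking path starts with $e$ and ends with $h$, and $d(e,h)$ for its number of steps, so that $d(e,e)=0$. These edges $h$ form the cone of $e$. Those with $d(e,h)=1$ are the children $e_1,\dots,e_K$ of $e$. The phases ahead of $e$ are the $\zeta_h,\zeta_{\bar h}$ with $h>e$. Setting $Q_e=\sum_{h>e}(P_h+P_{\bar h})$, we have
\be\label{flux}
U(P_e+Q_e)U^*=P_{\bar e}+Q_e.
\ee
In particular $|\psi(e)|=|\psi(\bar e)|$ for every eigenvector $\psi$.

\begin{rem}\label{hered}
Suppose that a property holds for an oriented edge if and only if it holds for at least one of its children. If it holds somewhere, it holds along a ray, and for any $e$ this ray eventually lies in the cone of $e$ or of $\bar e$. The property then holds for at least one orientation of every edge.
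\end{rem}

\subsection{Periodic and Rooted Trees}\label{secper}

Let $G$ be a finite connected graph, possibly with loops and multiple edges, whose degrees are at least two and not all equal to two. The walk is called periodic if $\cT$ is the universal cover of $G$ and the matrices $S(x)$ are lifted from $G$. A rooted walk is obtained from a periodic one by keeping the edges of one cone, with both orientations, and turning the initial vertex into a leaf with $S=1$.

The coined walks of \cite{HJ} on the homogeneous tree of degree $q$ are periodic, with $N=1$. One identifies a site and a coin state with the edge along which the walker has arrived. The graph $G$ is a bouquet of $q/2$ loops for even $q$, and consists of two vertices joined by $q$ edges for odd $q$. The matrices $S(x)$ are the coin $C\in U(q)$ with permuted rows and columns, so (H) holds in particular when $C$ has no zero entry.

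For $q=3$, label edges and coin states by $\Z/3\Z$. In \cite{HJ,JM}, the coin state $i$ leaves an even site along the edge $i+1$ and an odd site along the edge $i+2$. For a circulant coin $C_{ij}=c_{i-j}$ this gives
\be\label{circS}
S_{ji}(x)=c_{j-i+1}\ \ \mbox{for even }x,\qquad S_{ji}(x)=c_{j-i-1}\ \ \mbox{for odd }x.
\ee
The walk of \cite{JM} on the rooted binary tree is the direct sum of two rooted walks.

\subsection{Reflection Matrices}

For $|z|<1$, define the reflection matrix of the cone of $e$ by
\be\label{defR}
R_e(z)=P_{\bar e}U_0(1-zQ_eU)^{-1}P_e .
\ee
Thus $R_e(z)\psi(e)=(U_0\psi)(\bar e)$ whenever $\psi\in\cK$ satisfies $Q_e\psi=zQ_eU\psi$. The matrix $R_e(z)$ depends only on the phases ahead of $e$. It is analytic in $z$, and it is a contraction by (\ref{flux}).

Split the matrix $S$ at the head of $e$ into blocks, with index $0$ for the port of $e$ and $*$ for the other ports. For $F=\diag(f_1,\dots,f_K)$ put
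\be\label{defa}
a(F)=(a_j(F))_{j=1}^K=(1-S_{**}F)^{-1}S_{*0},\qquad R(F)=S_{00}+S_{0*}Fa(F).
\ee
Solving the equation $\psi=zU\psi$ at this vertex gives
\be\label{rec}
R_e=R(F),\qquad \psi(e_j)=z\zeta_{e_j}a_j(F)\psi(e),\qquad\mbox{where } f_j=z^2\zeta_{\bar e_j}R_{e_j}\zeta_{e_j}.
\ee
Since $S$ maps $(v,Fa(F)v)$ to $(R(F)v,a(F)v)$, unitarity yields
\be\label{ward}
1-R(F)^*R(F)=a(F)^*(1-F^*F)a(F).
\ee

The functions $R_e(z)$ and $\det(1-S_{**}F(z))$ are bounded and analytic, and the latter equals one at $z=0$. So for almost every $z\in\Ss$ the radial limits exist, $1-S_{**}F$ is invertible, and $R_e=R(F)$ still holds. In (\ref{defR}), $z$ enters only through the products $z\zeta_h$. Hence these statements hold almost surely for each fixed $z\in\Ss$, and the law of the boundary values does not depend on $z$. For $z\in\Ss$ we set
\be
X_e=1-R_e(z)^*R_e(z)\geq0 .
\ee

\begin{lem}\label{haar}
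Fix $e$ and $z\in\Ss$. For $h>e$, let $V_h\in U(N)$ be a function of the phases ahead of $h$, and let $u_h=z^2\zeta_{\bar h}V_h\zeta_h$. Then the matrices $u_h,\zeta_h$, $h>e$, are independent and Haar distributed. Those with $d(e,h)\leq n$ are independent of the phases at depth larger than $n$.
\end{lem}
\pf Given the phases at greater depth, $(\zeta_{\bar h},\zeta_h)\mapsto(u_h,\zeta_h)$ preserves Haar measure. Apply this at the depths $n,n-1,\dots,1$ in turn. \ep

\section{Weights and Cascades}

\begin{definition}
Let $e$ have children $e_1,\dots,e_K$. Let $u=\diag(u_1,\dots,u_K)$ have independent Haar distributed blocks, and let $v$ be an independent uniform unit vector of $\C^N$. Set
\be\label{defm}
A_j=|a_j(u)v|,\qquad m(e,e_j)=\E A_j .
\ee
For $h\geq e$, the weight $m(e,h)$ is the product of these numbers along the path from $e$ to $h$. The cascade $(W_e(h))_{h\geq e}$ is obtained by sampling the vector $(A_j)_j$ independently at every edge of the cone, and multiplying the entries along the path from $e$ to $h$.
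\end{definition}
Thus $W_e(e)=1$ and $\E W_e(h)=m(e,h)$.

\begin{lem}\label{propag}
Fix $z\in\Ss$, and suppose that all $R_h(z)$, $h>e$, are almost surely unitary. Let $\psi(e)$ be a uniform unit vector independent of the phases ahead of $e$, and define $\psi(h)$ for $h>e$ by (\ref{rec}). Then $(|\psi(h)|)_{h\geq e}$ has the law of $W_e$.
\end{lem}
\pf Apply Lemma \ref{haar} with $V_h=R_h$. The blocks of the matrices $F$ are independent and Haar distributed. The factors $\zeta_h$ are independent of them, and make the direction of each $\psi(h)$ uniform and independent of the preceding steps and of its siblings. \ep

Cascades describe the eigenvectors of finite trees exactly.

\begin{prop}\label{palm}
Let $\cT$ be finite and let $(\psi_k)$ be an orthonormal eigenbasis of $U$. For every $e$ and every Borel function $\Phi\geq0$,
\be\label{palmeq}
\E\sum_{k:\,\psi_k(e)\neq0}|\psi_k(e)|^2\,\Phi\Big(\big(|\psi_k(h)|/|\psi_k(e)|\big)_{h\geq e}\Big)=N\,\E\,\Phi(W_e).
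\ee
In particular, $\E\sum_k|\psi_k(e)||\psi_k(h)|=N\,m(e,h)$.
\end{prop}
\pf We may replace $\zeta_e$ by $\ex^{i\omega}\zeta_e$, with $\omega$ uniform. Fix the phases $\zeta$. The family $U(\omega)=\ex^{i\omega P_e}U$ has eigenvalues $\ex^{i\theta_k(\omega)}$ and orthonormal eigenvectors $\psi_k(\omega)$ which are analytic in $\omega$, and $\theta_k'=|\psi_k(e)|^2$. Write $\Phi_k$ for the value of $\Phi$ on $\psi_k$. A change of variables gives
\be\label{area}
\int_0^{2\pi}\sum_k|\psi_k(e)|^2\Phi_k\,d\omega=\int_0^{2\pi}\ \sum_{(k,\omega):\ \theta_k(\omega)\equiv\theta\ ({\rm mod}\ 2\pi)}\Phi_k\ d\theta .
\ee

Let $z=\ex^{-i\theta}$. Outside a finite set of $z$, the matrices $1-S_{**}F$ in the cones of $e$ and $\bar e$ are invertible. By induction from the leaves, the reflection matrices are then unitary and every solution of $\psi=zU(\omega)\psi$ obeys (\ref{rec}). Hence $\psi\mapsto\psi(e)$ is a bijection from these solutions onto $\ker(1-\ex^{i\omega}g_e(z))$, where
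\be\label{defg}
g_e(z)=z^2\zeta_eR_{\bar e}(z)\zeta_{\bar e}R_e(z).
\ee

For fixed $z$, the matrix $g_e(z)$ is Haar distributed and independent of all phases except $\zeta_e$. Its spectrum is almost surely simple, and each of its eigenvectors, labelled at random, is uniformly distributed. So the last sum in (\ref{area}) has $N$ terms, and each has expectation $\E\Phi(W_e)$ by Lemma \ref{propag}. Taking instead for $\Phi_k$ the indicator that the eigenvalue is multiple shows that almost surely only simple eigenvalues contribute. The choice of basis is thus irrelevant. \ep

\begin{lem}\label{sym}
Under (H), each variable $A=A_j$ in (\ref{defm}) is almost surely positive and satisfies $\E A^2=1$, so that $0<m=\E A\leq1$. The random variable $\xi$ with law
\be
\E\, \Phi(\xi)=m^{-1}\,\E[A\,\Phi(\log A)]
\ee
is symmetric, and $\E\,\ex^{\pm\xi}=1/m$.
\end{lem}
\pf Take a shortest directed path of ports $0\to l_1\to\dots\to l_n\to j$. In the power series of $a_j(F)$, the term of degree $n$ which is linear in each of $f_{l_1},\dots,f_{l_n}$ is $S_{jl_n}f_{l_n}\cdots f_{l_1}S_{l_10}$. This does not vanish identically. A non-zero rational function is non-zero almost everywhere on $U(N)^K$, so $A>0$ almost surely.

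Let $A'$ be the variable for the passage through the same vertex from port $j$ to port $0$. We claim that $A$ and $A'$ have the same law. Fix the $u_l$ at the remaining ports and eliminate these ports. This leaves a unitary $2N\times2N$ matrix $S'$, with $a_j=(1-S'_{jj}u_j)^{-1}S'_{j0}$. Multiplying $S'$ on either side by block diagonal unitaries changes neither conditional law. By the cosine-sine decomposition we may thus take $S'=\left(\begin{smallmatrix}r&i\tau\\ i\tau&r\end{smallmatrix}\right)$, with $r,\tau$ diagonal. This matrix is invariant under the exchange of the two ports, which proves the claim.

Now apply (\ref{palmeq}) to the star formed by this vertex and its neighbors, once from each of the two ports. Since $|\psi_k(h)|=|\psi_k(\bar h)|$, we get
\[
\E[A^2\Phi(1/A)]=\E\,\Phi(A')=\E\,\Phi(A).
\]
The choice $\Phi=1$ gives $\E A^2=1$. The functions $\Phi(s)=s\,\Phi_0(\log s)$ give the symmetry of $\xi$. Finally, $\E\,\ex^{-\xi}=1/m$ by definition. \ep

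Along a path $e=h_0<h_1<\cdots$, let $\Xi_n$ be the sum of independent copies of the variables $\xi$ of the first $n$ steps. Then
\be\label{tilt}
\E\,\Phi\big((\log W_e(h_i))_{i\leq n}\big)=m(e,h_n)\,\E\big[\ex^{-\Xi_n}\Phi((\Xi_i)_{i\leq n})\big].
\ee
Let $\sigma^2$ be the largest of the finitely many variances of the $\xi$. By symmetry and Chebyshev's inequality, $\Pb(0\leq\Xi_n\leq2\sigma\sqrt n)\geq3/8$. Therefore
\be\label{ld}
\Pb(W_e(h)\geq1)\geq\tfrac38\,\ex^{-2\sigma\sqrt{d(e,h)}}\,m(e,h).
\ee

A cutset of the cone of $e$ is a finite set $\Pi$ of its edges which meets every infinite ray starting with $e$. We set
\be\label{defL}
\Lambda_e=\sup\Big\{\gamma>0\ :\ \inf_\Pi\sum_{h\in\Pi}m(e,h)\gamma^{-d(e,h)}>0\Big\},\qquad\Lambda=\max(\Lambda_e,\Lambda_{\bar e}),
\ee
with $\Lambda_e=0$ for a finite cone. Since $\Lambda_e=\max_j\Lambda_{e_j}$, Remark \ref{hered} shows that $\Lambda$ does not depend on $e$. With all weights replaced by one, it is the branching number $\br(\cT)$ of \cite{L}.

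\subsection{Special Cases}\label{special}

{\bf Periodic and rooted walks.} The one-step weights form a matrix indexed by the oriented edges of $G$. It has the same non-zero entries as the non-backtracking matrix, which is irreducible under the assumptions of Section \ref{secper}, see \cite{KoS}. Let $\gamma$ be its Perron eigenvalue and $\pi>0$ a right eigenvector. Then
\be\label{perflow}
I(h)=m(e,h)\,\gamma^{-d(e,h)}\,\pi(h)/\pi(e)
\ee
equals the sum of its values on the children of $h$, so it sums to one on every minimal cutset. Hence $\Lambda_e=\Lambda=\gamma$ for every infinite cone.
\medskip

\noindent{\bf Circulant coins.} Let $N=1$ and $S_{ji}=s_{j-i}$, with $i,j\in\Z/3\Z$. The six weights are equal, by the cyclic symmetry and the equality in law of $A$ and $A'$. By (\ref{defa}), their value is
\be\label{defw}
w(s_0,s_1,s_2)=\int_{\Ss^2}\frac{|s_1+(s_2^2-s_0s_1)u_2|}{|1-s_0(u_1+u_2)+(s_0^2-s_1s_2)u_1u_2|}\,du_1\,du_2 .
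\ee
For the walk (\ref{circS}) we obtain $\Lambda^2=4\,w(c_1,c_2,c_0)\,w(c_2,c_0,c_1)$.
\medskip

\noindent{\bf A network model.} Let $N=1$ and let $\cT_0$ be any infinite tree of bounded degree. Put at each vertex a matrix which permutes the ports cyclically. Insert in the middle of each edge a vertex with matrix $\left(\begin{smallmatrix}r&i\tau\\ i\tau&r\end{smallmatrix}\right)$, where $0<\tau<1$ and $r=\sqrt{1-\tau^2}$. As in \cite{CC}, this describes closed orbits coupled by tunneling. At the original vertices $A=1$. At the new ones $A=\tau/|1-ru|$, so by Gauss's formula their weight is
\be
\kappa(\tau)=\int_\Ss\frac{\tau\,du}{|1-ru|}=\frac{\tau}{\AGM(1,\tau)},
\ee
where $\AGM$ is the arithmetic-geometric mean. The function $\kappa$ increases from $0$ to $1$, and $\Lambda^2=\kappa(\tau)\br(\cT_0)$.

\section{Spectral Analysis}

\subsection{Spectral Measure}

Let $P$ be either $P_e$ or $P_e+P_{\bar e}$, and let $\mu$ be the spectral measure of $U$ compressed to the range of $P$. By (\ref{defR}), we have $P(1-zU)^{-1}P=(1-g(z))^{-1}$. In the first case $g=g_e$ is given by (\ref{defg}), and we write $\mu=\mu_e$. In the second case
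\be\label{g2}
g=\begin{pmatrix}0&z\zeta_eR_{\bar e}\\ z\zeta_{\bar e}R_e&0\end{pmatrix}.
\ee
The Carath\'eodory function of $\mu$ is therefore
\be\label{cara}
\int_\Ss\frac{1+zs}{1-zs}\,d\mu(s)=(1+g(z))(1-g(z))^{-1}.
\ee
The density of the absolutely continuous part of $\mu$ at $s=\bar z$ is the real part of its boundary value, see \cite{Si}, namely
\be\label{dens}
\rho=(1-g)^{-1}(1-gg^*)(1-g^*)^{-1}.
\ee
Replacing $\zeta_e$ by $\lambda\zeta_e$ multiplies $g_e$ by $\lambda$. By (\ref{cara}), the average of $\mu_e$ over $\lambda\in\Ss$ is Lebesgue measure times the identity.

The next lemma compares the recursion (\ref{ward}) with its linearization at a unitary $F$. It does not require $F$ to be close to unitary.

\begin{lem}\label{stab}
Let $F=u(F^*F)^{1/2}$ be a contraction, with $u$ unitary. Suppose that $1-S_{**}F$ and $1-S_{**}u$ are invertible, and let $M=\|(1-S_{**}u)^{-1}\|$. If $0\leq Y\leq1-F^*F$ and $\|Y\|\leq\delta$, then
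\be
1-R(F)^*R(F)\geq(1+\sqrt\delta M)^{-2}\,a(u)^*Ya(u).
\ee
\end{lem}
\pf Fix $v$, and put $\ffi=a(F)v$, $\ffi_0=a(u)v$ and $\eta^2=|v|^2-|R(F)v|^2$. By (\ref{ward}), $\eta^2=\langle\ffi,(1-F^*F)\ffi\rangle$. We have
\[
(1-S_{**}u)(\ffi_0-\ffi)=S_{**}u\,(1-(F^*F)^{1/2})\ffi .
\]
Since $(1-s)^2\leq1-s^2$ on $[0,1]$, it follows that $|\ffi_0-\ffi|\leq M\eta$. Hence
$|Y^{1/2}\ffi_0|\leq|Y^{1/2}\ffi|+\sqrt\delta M\eta\leq(1+\sqrt\delta M)\eta$. \ep

We apply the lemma with measurably chosen polar decompositions $R_h=V_h(R_h^*R_h)^{1/2}$, where $V_h\in U(N)$. The blocks of $u$ are then the matrices $u_h$ of Lemma \ref{haar}, and those of $1-F^*F$ are $\zeta_h^*X_h\zeta_h$.

\begin{prop}\label{dich}
If $\E\Tr X_e=0$ for all $e$, the spectrum of $U$ is almost surely purely singular. Otherwise it is almost surely purely absolutely continuous. Moreover, for each $e$ the event $X_e\neq0$ has probability zero or one.
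\end{prop}
\pf Fix $z\in\Ss$. If all $X_{e_j}$ vanish, so does $X_e$, by (\ref{ward}). Conversely, Lemma \ref{stab} with $\delta=1$ bounds $X_e$ below by a positive multiple of $a_j(u)^*\zeta_{e_j}^*X_{e_j}\zeta_{e_j}a_j(u)$. Here $a_j(u)\neq0$, and $\zeta_{e_j}$ is independent of $u$ and $X_{e_j}$. So almost surely $X_e\neq0$ if and only if some $X_{e_j}\neq0$. By iteration, $\{X_e\neq0\}$ coincides almost surely with a tail event, which gives the last statement.

If all $X_e$ vanish, then $g_e$ is unitary almost everywhere on $\Ss$, and $\rho=0$.

Otherwise, Remark \ref{hered} shows that for every $e$ the matrix $g_e(z)$ is almost surely not unitary. An eigenvector of $g_e$ with an eigenvalue in $\Ss$ lies in the proper subspace $\ker(1-g_e^*g_e)$, and is also an eigenvector of the unitary polar factor of $g_e$. Given all phases but $\zeta_e$, the subspace is fixed and the polar factor is Haar distributed. Thus $g_e$ almost surely has spectral radius less than one. The average of $\rho={\rm Re}\,(1+\lambda g_e)(1-\lambda g_e)^{-1}$ over $\lambda\in\Ss$ is then the identity. So $\E\rho=1$, and the absolutely continuous part of $\mu_e$ almost surely carries all the mass. \ep

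The following estimates, proved in the Appendix, decide between the two cases.

\begin{thm}\label{maintech}
Assume (H) and let $e$ be an oriented edge.\\
a) For every cutset $\Pi$ of the cone of $e$, we have $\E\Tr X_e\leq N\sum_{h\in\Pi}m(e,h)$.\\
b) If $\Lambda_e>1$, then $\E\Tr X_e>0$.
\end{thm}

\subsection{Spectral Diagram}

Given $e$, let $\chi_n$ be the projection onto both orientations of the edges lying at depth more than $n$ in the cone of $e$ or of $\bar e$. For a vertex $x$, let $P_x$ be the projection onto the edges arriving at $x$.

\begin{thm}\label{maingen}
Assume (H). The spectrum of $U$ is almost surely of a single, non-random type.\\
a) It is purely absolutely continuous if $\Lambda>1$, and purely singular if $\Lambda<1$.\\
b) It is pure point if and only if $\sum_{h\geq e}W_e(h)^2<\infty$ almost surely for every $e$. In this case, for every $e$,
\be\label{dynloc}
\lim_{n\to\infty}\E\sup_{t\in\Z}\|\chi_nU^tP_e\|_2^2=0 .
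\ee
A sufficient condition is that $\sum_{h\geq e}m(e,h)<\infty$ for every $e$.
\end{thm}

\begin{thm}\label{mainper}
Let $U$ be a periodic or rooted walk satisfying (H), so that $\Lambda$ is the Perron eigenvalue of the matrix of weights (\ref{defm}).\\
a) If $\Lambda\leq1$, the spectrum is almost surely pure point and (\ref{dynloc}) holds. If $\Lambda<1$, the expectation in (\ref{dynloc}) is $O(\Lambda^n)$.\\
b) If $\Lambda>1$, the spectrum is almost surely purely absolutely continuous. In the periodic case, with $y$ running over one lift of each vertex of $G$,
\be\label{ball}
\liminf_{t\to\infty}\frac1t\sum_y\E\sum_{x\in\cT}{\rm dist}(x,y)\,\|P_xU^tP_y\|_2^2>0 .
\ee
\end{thm}

\begin{rems}{\ \\}
i) The law of $U$ is invariant under multiplication by a complex number of modulus one. The transition is therefore driven by the coins, and occurs at all points of $\Ss$ at once.\\
ii) Ballistic transport in the absolutely continuous spectrum of the Anderson model on trees was proved, for time averages, in \cite{AW2}.
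\end{rems}

\noindent{\bf Proof of Theorem \ref{maingen}:}
Part a) follows from Theorem \ref{maintech} and Proposition \ref{dich}. Since the factors $A$ are positive, the convergence of $\sum_hW_e(h)^2$ is a tail event. We show that convergence for all $e$ implies (\ref{dynloc}) and pure point spectrum, and that otherwise there are no eigenvalues. Together with Proposition \ref{dich}, this also proves that the type is pure.
\medskip

{\em Localization.} Let $Z_{e,n}=\sum_{d(e,h)>n}W_e(h)^2$. We claim that
\be\label{dynbound}
\E\sup_{t}\|\chi_nU^tP_e\|_2^2\leq4N^2\big(\E\min(1,Z_{e,n})+\E\min(1,Z_{\bar e,n})\big).
\ee
By monotone convergence, it suffices to consider a bounded range of times. We may then cut the tree far from $e$, putting $S=1$ at the new leaves. In the finite tree, $U^tP_e=\sum_k\ex^{it\theta_k}\psi_k\,\psi_k(e)^*$. For $\psi_k(e)\neq0$ let $y_k=\|\chi_n\psi_k\|/|\psi_k(e)|$. Using orthogonality for the terms with $y_k>1$ and the triangle inequality for the others, we get
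\[
\|\chi_nU^tP_e\|_2\leq\Big(\sum_{y_k>1}|\psi_k(e)|^2\Big)^{1/2}+\sum_{y_k\leq1}|\psi_k(e)|^2y_k .
\]
As $\sum_k|\psi_k(e)|^2=N$, the square of the right side is at most $2N\sum_k|\psi_k(e)|^2\min(1,y_k^2)$. Split $y_k^2$ into the contributions of the two cones, in which the two orientations of an edge contribute equally. Proposition \ref{palm}, applied at $e$ and at $\bar e$, gives (\ref{dynbound}).

If the cascades are square summable, (\ref{dynloc}) follows. The orbits of the vectors of $\cK_e$ are then almost surely relatively compact, so these vectors lie in the pure point subspace. The sufficient condition follows from
\be\label{first}
\E\min(1,Z_{e,n})\leq\E Z_{e,n}^{1/2}\leq\sum_{d(e,h)>n}m(e,h).
\ee

{\em Absence of eigenvalues.} Suppose that some cascade is almost surely not square summable. By Remark \ref{hered}, every edge has an orientation $e$ for which this is so. It suffices to prove that almost surely all eigenvectors vanish on such an $e$. By Proposition \ref{dich}, we may assume that all $X_h$ vanish.

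Let $\cN$ be the set of $z\in\Ss$ for which at least one of the following two conditions fails.
\begin{itemize}
\item In the cones of $e$ and $\bar e$, the radial limits $R_h(z)$ exist and are unitary, and the matrices $1-S_{**}F$ are invertible.
\item No eigenvector of $g_e(z)$ generates through (\ref{rec}) a square summable function on the cone of $e$.
\end{itemize}
For fixed $z$, the matrix $g_e(z)$ is Haar distributed and independent of the phases ahead of $e$. By Lemma \ref{propag} and Fubini's theorem, $\cN$ almost surely has measure zero. It is unchanged when $\zeta_e$ is replaced by $\lambda\zeta_e$. Averaging over $\lambda$ shows that almost surely $\mu_e$ gives no mass to $\{\bar z:z\in\cN\}$.

Now let $\psi=zU\psi$, with $\psi\in\cK$ and $z\notin\cN$. For $h$ in either cone, the vector $\psi'=(P_h+Q_h)\psi$ satisfies $(1-zQ_hU)\psi'=P_h\psi$. By the mean ergodic theorem for contractions,
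\[
\lim_{r\uparrow1}\,(1-rzQ_hU)^{-1}P_h\psi=\psi'-\eta,\qquad\mbox{with }\ \eta=zQ_hU\eta .
\]
Comparing norms gives $U\eta=Q_hU\eta$, so $(U_0\eta)(\bar h)=0$. Hence $R_h(z)\psi(h)=(U_0\psi)(\bar h)$. Thus $\psi$ obeys (\ref{rec}), and $g_e(z)\psi(e)=\psi(e)$. Since $z\notin\cN$, this forces $\psi(e)=0$. \ep

\noindent{\bf Proof of Theorem \ref{mainper}:}
By (\ref{perflow}), $\sum_{d(e,h)=n}m(e,h)\leq C\Lambda^n$. The case $\Lambda<1$ thus follows from (\ref{dynbound}) and (\ref{first}). The spectral statement for $\Lambda>1$ is part of Theorem \ref{maingen}.
\medskip

{\em The critical case.} Let $\Lambda=1$. The cascades of a rooted walk are restrictions of those of the periodic one, so we consider the latter. The sums $\sum_{d(e,h)=n}\pi(h)W_e(h)$ form a positive martingale, hence $\sup_hW_e(h)<\infty$ almost surely. It is therefore enough to prove, for each $L>0$, that
\be\label{trunc}
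\E\sum_{h\geq e}W_e(h)^2\,{\bf 1}\{W_e(h')\leq\ex^L\mbox{ for all }e\leq h'\leq h\}<\infty .
\ee
The numbers (\ref{perflow}) are the probabilities that a certain Markov ray passes through $h$, and $m(e,h)\leq CI(h)$. By (\ref{tilt}), the left side of (\ref{trunc}) is at most $C$ times the supremum over all rays of
\be\label{green}
\E\sum_{n<T}\ex^{\Xi_n},\qquad\mbox{where }\ T=\inf\{n:\Xi_n>L\}.
\ee

At a step of weight one, the eigenvector equation shows that $\pi$ does not increase. It decreases by at least a fixed amount if the vertex has degree three or more, and such vertices occur along every ray with bounded gaps. So the steps of weight less than one occur with bounded gaps too. At these steps $\xi$ has positive variance, by Lemma \ref{sym}.

Consequently, for large $n$, any sum of $n$ consecutive increments is symmetric, with variance at least $cn$ and fourth moment at most $Cn^2$. By the Paley-Zygmund inequality it exceeds $c'\sqrt n$ with probability at least $c'$, uniformly in the ray. So for $r\geq1$, each visit of $\Xi$ to $[L-r,L]$ before time $T$ is followed by $T$ within $Cr^2$ steps with conditional probability at least $c'$. The expected number of such visits is thus $O(r^2)$. Hence (\ref{green}) is at most $C\ex^L\sum_{r\geq1}r^2\ex^{-r}$. This proves (\ref{trunc}), and Theorem \ref{maingen} b) applies.
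\medskip

{\em Ballistic transport.} Let $\Lambda>1$. Fix $e$, and set $\chi=P_e+Q_e$ and $J=P_e-P_{\bar e}$. By (\ref{flux}),
\[
J_t:=\chi-U^t\chi U^{-t}=\sum_{s=0}^{t-1}U^sJU^{-s}.
\]
The number $\|J_t\|_2^2$ is the sum of $\|P_xU^tP_y\|_2^2$ over the pairs of vertices separated by $e$. Each pair is separated by ${\rm dist}(x,y)$ edges, and the law of $U$ is invariant under the covering group. So the sum in (\ref{ball}) equals the sum of $\E\|J_t\|_2^2$ over the unoriented edges of $G$.

Let $\rho$ be the density (\ref{dens}) for the matrix (\ref{g2}), and let $\rho_L=\rho\,{\bf 1}\{\|\rho\|\leq L\}$. Multiply $J_t$ on both sides by the spectral projection of $U$ onto $\{\|\rho\|\leq L\}$. This gives
\[
\frac1t\|J_t\|_2^2\geq\sum_{|n|<t}\Big(1-\frac{|n|}t\Big)\Tr\big(J\hat\rho_L(n)J\hat\rho_L(n)^*\big)\ \longrightarrow\ \int_\Ss\Tr(J\rho_LJ\rho_L),
\]
by Parseval's identity. Write $\rho=VV^*$, with $V=(1-g)^{-1}(1-gg^*)^{1/2}$, so that $\Tr(J\rho J\rho)=\|V^*JV\|_2^2$. Letting $L\to\infty$ and using Fatou's lemma, we see that it remains to show that $V^*JV\neq0$ with positive probability.

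The upper left block of $V^*JV$ is $\Theta^*\Theta$, where
\[
\Theta=X_e^{1/2}(1-g_e)^{-1}\Delta,\qquad\Delta=\zeta_e(1-R_{\bar e}R_{\bar e}^*)^{1/2}\zeta_e^* .
\]
Both $X_e$ and $X_{\bar e}$ are almost surely non-zero, since $\Lambda_e=\Lambda_{\bar e}>1$. As $\zeta_e$ is independent of $R_e$ and $R_{\bar e}$, we have $X_e^{1/2}\Delta\neq0$ almost surely. This matrix is the average of $\Theta$ under $\zeta_{\bar e}\mapsto\lambda\zeta_{\bar e}$, because $g_e$ has spectral radius less than one. Hence $\Theta\neq0$ with positive probability. \ep

\subsection{Applications}

\begin{cor}\label{corcirc}
Let $C=(c_{i-j})\in U(3)$ be a circulant coin. Consider the walk of \cite{JM} with uniform random phases, on the homogeneous tree of degree three or on the rooted binary tree. With $w$ given by (\ref{defw}), its spectrum is almost surely purely absolutely continuous if
\be\label{critcirc}
w(c_1,c_2,c_0)\,w(c_2,c_0,c_1)>1/4,
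\ee
and almost surely pure point otherwise.
\end{cor}
\pf If $|c_1|=1$ or $|c_2|=1$, every other vertex reflects totally. The walk is then a direct sum of finite blocks, and the left side of (\ref{critcirc}) vanishes. In all other cases (H) holds and Theorem \ref{mainper} applies. \ep

The mean value property gives $w(s_0,s_1,s_2)\geq\max(|s_1|,|s_2|)$. For instance, the Grover coin $(c_0,c_1,c_2)=(-1/3,2/3,2/3)$ satisfies (\ref{critcirc}).

\begin{cor}\label{cornet}
Consider the network model of Section \ref{special} on an infinite tree $\cT_0$ of bounded degree.\\
a) The spectrum is almost surely purely absolutely continuous if $\tau\br(\cT_0)>\AGM(1,\tau)$, and purely singular if $\tau\br(\cT_0)<\AGM(1,\tau)$.\\
b) Suppose that the vertices of generation $n$ of $\cT_0$ have three children if $(2i)!\leq n<(2i+1)!$ for some $i\geq1$, and two children otherwise. Then the spectrum is almost surely pure point for $\kappa(\tau)<1/3$, purely singular continuous for $1/3<\kappa(\tau)<1/2$, and purely absolutely continuous for $\kappa(\tau)>1/2$.
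\end{cor}
\pf Part a) is Theorem \ref{maingen} a). The tree in b) contains a binary tree and has $2^{n+o(n)}$ vertices in the generations $n=(2i)!$, so $\br(\cT_0)=2$. If $\kappa<1/3$, the weights are summable. It remains to show that the cascade is not square summable for $\kappa>1/3$.

By (\ref{ld}), there is $k$ such that, in the ternary tree, the expected number of paths of $k$ generations along which the product of the $A$'s is at least one exceeds two. Concatenations of such paths form a Galton-Watson process with bounded offspring. For large $j$, it has at least $2^j$ individuals at time $j$ with probability at least some $c>0$.

Start this process from one edge of generation $(2i)!$, and use $A\geq\tau/2$ before that edge. With probability at least $c$,
\[
\sum_hW_e(h)^2\geq(\tau/2)^{2(2i)!+2}\ 2^{\lfloor 2i\,(2i)!/k\rfloor-1}.
\]
The right side tends to infinity with $i$. \ep

\begin{rems}{\ \\}
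i) On the binary tree the critical amplitude solves $\AGM(1,\tau)=2\tau$, which gives $\tau\approx0.298$.\\
ii) The infinite clusters of percolation with parameter $p$ on the tree of degree $K+1$ have branching number $pK$, see \cite{L}. The weights are almost surely summable when $pK\kappa(\tau)<1$. So the quantum percolation threshold of the network model is $p=1/(K\kappa(\tau))$, strictly above the classical value $1/K$.
\end{rems}

Finally, the diagram is stable under changes of the law of the phases. The proof is in the Appendix.

\begin{prop}\label{nonunif}
Assume (H), and let $q$ be the largest degree. Let the $\zeta_e$ be independent, with densities between $\ex^{-\eps}$ and $\ex^{\eps}$ with respect to Haar measure, and define $m$ and $\Lambda$ as before. If $\Lambda>\ex^{2q\eps}$, the spectrum is almost surely purely absolutely continuous. If the walk is periodic or rooted and $\Lambda<\ex^{-2q\eps}$, it is almost surely pure point.
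\end{prop}

\section{Appendix}

\subsection{Proof of Theorem \ref{maintech}}

We write $|h|=d(e,h)$. Boundary values are taken at $z=1$.
\medskip

\noindent{\bf Part a).} We may assume that $\Pi$ is minimal and $e\notin\Pi$. Only finitely many edges of the cone of $e$ lie outside the cones of the elements of $\Pi$. Call them interior. For $|\lambda|\leq1$, run the recursion (\ref{rec}) on the interior edges, starting from $R_h=\lambda$ for $h\in\Pi$. Let $R_e^\lambda$ be the result. Let $\psi^\lambda$ be the amplitudes generated by an independent uniform unit vector $\psi^\lambda(e)=v$.

For $|z|<1$, the true matrix $R_e(z)$ is a holomorphic function of the matrices $z^2\zeta_{\bar h}R_h\zeta_h$, $h\in\Pi$. These are independent of the phases of the interior edges, and their law is invariant under a common rotation. The conditional expectation of $R_e(z)$ given the interior phases is therefore $R_e^0(z)$. Letting $z\to1$ and using Jensen's inequality, we get
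\be\label{jensen}
N^{-1}\E\Tr X_e=\E(1-|R_ev|^2)\leq\E(1-|R_e^0v|^2).
\ee

At $z=1$, iteration of (\ref{ward}) gives
\be\label{wardit}
1-|R_e^\lambda v|^2=(1-|\lambda|^2)\sum_{h\in\Pi}|\psi^\lambda(h)|^2 .
\ee
So for $h\in\Pi$ the rational function $\lambda\mapsto\psi^\lambda(h)$ has no pole in the open disc. For $|\lambda|=1$, Lemma \ref{propag} applied to the finite tree gives $\E|\psi^\lambda(h)|=m(e,h)$. The function is thus almost surely integrable on $\Ss$, and has no pole there either. By the mean value property, $\E|\psi^0(h)|\leq m(e,h)$. The quantity (\ref{wardit}) lies in $[0,1]$, so it is bounded by its square root. Hence (\ref{jensen}) is at most $\sum_{h\in\Pi}\E|\psi^0(h)|\leq\sum_{h\in\Pi}m(e,h)$. \ep

\noindent{\bf Part b).} Let $R^{(n)}_h$ and $X^{(n)}_h$ be obtained by running (\ref{rec}) from $R_h=0$ at depth $n$. Then $R_e^{(n)}(z)-R_e(z)=O(z^{2n})$, so the boundary values of $R_e^{(n)}$ converge weakly to those of $R_e$ in $L^2$ of the phases and of $z\in\Ss$. By lower semicontinuity of the norm, and since the laws do not depend on $z$,
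\be\label{lsc}
\E\Tr X_e\geq\limsup_{n\to\infty}\E\Tr X_e^{(n)} .
\ee
We bound the right side from below in three steps.
\medskip

{\em Step 1: comparison with a maximal flow.} Fix $n$ and $0<\delta\leq1$, and let $y_h=\min(\delta,\Tr X_h^{(n)})$. Given the phases $\zeta$, choose independently for each $h$ a vector $v_h$ from an orthonormal eigenbasis of $X_h^{(n)}$, with probabilities proportional to the eigenvalues. If $X_h^{(n)}=0$, take a fixed unit vector. Put $b_h=\zeta_h^*v_h$, so that
\be\label{minor}
0\leq y_h\,\E[b_hb_h^*\,|\,\zeta]\leq\zeta_h^*X_h^{(n)}\zeta_h .
\ee

Let $u_h$ be the matrices of Lemma \ref{haar} for the polar factors of the $R_h^{(n)}$. Reveal the variables in order of decreasing depth, each $v_h$ before the two phases of $h$. As in that lemma, the $u_h$ and $b_h$, $h>e$, are all independent, with $u_h$ Haar distributed and $b_h$ uniform.

For an edge $h$ with children $h_j$, set $u=\diag(u_{h_j})$ and
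\[
M_h=\|(1-S_{**}u)^{-1}\|,\qquad \tilde A_{h_j}=|a_j(u)^*b_{h_j}|,\qquad B_{h_j}=(1+\sqrt\delta M_h)^{-2}\tilde A_{h_j}^2 .
\]
The families $(M_h,(\tilde A_{h_j})_j)$ are independent for different $h$, and $\tilde A_{h_j}\leq M_h$. A square matrix and its adjoint have the same singular values, so each $\tilde A_{h_j}$ has the law of the corresponding $A_j$.

Apply Lemma \ref{stab}, taking for the blocks of $Y$ the middle terms of (\ref{minor}) at the children of $h$. Taking the trace, we obtain
\[
y_h\geq\min\Big(\delta,\ \sum_jy_{h_j}\E[B_{h_j}\,|\,\zeta]\Big).
\]
Define $\tilde y_h=\delta$ at depth $n$, and $\tilde y_h=\min(\delta,\sum_jB_{h_j}\tilde y_{h_j})$ at smaller depths. Given $\zeta$, the variables $B_{h_j}$ and $\tilde y_{h_j}$ are independent, because they involve different samples $v$. By induction and concavity of $\min(\delta,\cdot)$, we get $y_h\geq\E[\tilde y_h\,|\,\zeta]$.

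Let $B(h)=\prod_{e<h'\leq h}B_{h'}$. Solving the recursion for $\tilde y$ yields
\be\label{mincut}
\E\Tr X_e^{(n)}\geq\E\,\tilde y_e=\delta\ \E\min_\Pi\sum_{h\in\Pi}B(h),
\ee
where $\Pi$ runs over the sets which meet every path from $e$ to depth $n$.
\medskip

{\em Step 2: a percolation.} Since $\Lambda_e>1$, the infimum in (\ref{defL}) is positive for some $\gamma>1$. By the max-flow min-cut theorem, see \cite{L}, there is a function $I\geq0$ on the cone such that
\be\label{flow}
I(e)=1,\qquad I(h)=\sum_jI(h_j),\qquad I(h)\leq C\,m(e,h)\gamma^{-|h|}.
\ee
Choose $k$ with $\gamma^k\ex^{-2\sigma\sqrt k}\geq16$. A block is a path from an edge $h$ whose depth is a multiple of $k$ to an edge $h'\geq h$ with $d(h,h')=k$. Call the block open if the product of the $\tilde A$ along it is at least one, and if its $k$ variables $M$ are at most $M_0$. By (\ref{ld}) and (H), we can fix $M_0\geq1$ so large that every block is open with probability at least
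\be\label{open}
\tfrac14\ex^{-2\sigma\sqrt k}m(h,h')\geq4\gamma^{-k}m(h,h').
\ee
These probabilities are bounded below by some $p_0>0$. We now fix $\delta$ such that $(1+\sqrt\delta M_0)^{2k}\leq2$, and let $n$ be a multiple of $k$. No constant below depends on $n$.

For $|h|=jk$, let $O_h$ be the event that the $j$ blocks between $e$ and $h$ are open, and let $p(h)=\Pb(O_h)$. By (\ref{open}), $p(h)\geq4^j\gamma^{-jk}m(e,h)$. Together with (\ref{flow}), this gives
\be\label{level}
\sum_{|h|=jk}I(h)^2/p(h)\leq C4^{-j}.
\ee

{\em Step 3: a flow of bounded energy.} For $|h|\leq n$, define
\[
\nu(h)=\sum_{h'\geq h,\ |h'|=n}\frac{I(h')}{p(h')}\,{\bf 1}_{O_{h'}},
\]
so that $\E\,\nu(e)=1$. Let $h',h''$ have depth $n$, and let $h$ be their last common ancestor whose depth is a multiple of $k$. Beyond the blocks which start at $h$, the two paths involve independent variables. Hence
\[
\Pb(O_{h'}\cap O_{h''})\leq\frac{p(h')p(h'')}{p_0\,p(h)}.
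\]
Summing over pairs and using (\ref{level}), we find
\be\label{second}
\E\sum_{|h|=jk}\nu(h)^2\leq\frac1{p_0}\sum_{j\leq i\leq n/k}\ \sum_{|h|=ik}\frac{I(h)^2}{p(h)}\leq C4^{-j}.
\ee
The same bound holds at the depths between $jk$ and $(j+1)k$, since $\nu(h)$ is the sum of its values on the children of $h$.

The product of the factors $B$ over an open block is at least $1/2$, and each factor is at most $M_0^2$. So if $\nu(h)>0$ and $jk\leq|h|<(j+1)k$, then $B(h)\geq2^{-j-1}M_0^{-2k}$. By (\ref{second}), the energy
\[
\cE=\sum_{h:\ \nu(h)>0}\nu(h)^2/B(h)
\]
satisfies $\E\,\cE\leq C\sum_j2^{j}4^{-j}\leq C'$.

For every set $\Pi$ in (\ref{mincut}), the Cauchy-Schwarz inequality gives
\[
\nu(e)\leq\sum_{h\in\Pi}\nu(h)\leq\Big(\cE\sum_{h\in\Pi}B(h)\Big)^{1/2}.
\]
Take the minimum over $\Pi$, then the expectation, and use Cauchy-Schwarz again. We get $1\leq C'\,\E\min_\Pi\sum_{h\in\Pi}B(h)$. By (\ref{mincut}) and (\ref{lsc}), $\E\Tr X_e\geq\delta/C'$. \ep

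\subsection{Proof of Proposition \ref{nonunif}}

{\em Localization.} Consider a finite tree and $h\geq e$. At the cost of a factor $\ex^\eps$, we may take $\zeta_e$ Haar distributed. Then (\ref{area}) expresses $\E\sum_k|\psi_k(e)||\psi_k(h)|$ as $N$ times the average over $z$ of $\E|\psi(h)|$, with $\psi$ as in Lemma \ref{propag}.

The vector $\psi(h)$ is a function of $\psi(e)$ and of the pairs $(u_{h'},\zeta_{h'})$, where $h'$ runs over the children of the edges preceding $h$ on the path. There are at most $q\,d(e,h)$ such pairs. Revealed in order of decreasing depth, each has conditional density at most $\ex^{2\eps}$. Therefore
\[
\E\sup_t\|P_hU^tP_e\|_2\leq\E\sum_k|\psi_k(e)||\psi_k(h)|\leq N\ex^{\eps}\,\ex^{2q\eps\,d(e,h)}\,m(e,h),
\]
and the same bound holds when $P_h$ is replaced by $P_{\bar h}$, or $P_e$ by $P_{\bar e}$. As for (\ref{dynbound}), the estimate on the left side passes to the infinite tree. It is summable over $h$ when $\Lambda<\ex^{-2q\eps}$. The orbits are then relatively compact, and the spectrum is pure point.
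\medskip

{\em Delocalization.} Choose $e$ with $\Lambda_e>\ex^{2q\eps}$, and take $\gamma>\ex^{2q\eps}$ in (\ref{flow}). The law of each pair $(\zeta_h,\zeta_{\bar h})$ dominates $\ex^{-2\eps}$ times Haar measure. We may thus mark the edges independently with probability $\ex^{-2\eps}$, in such a way that marked edges carry Haar distributed pairs.

For almost every $z\in\Ss$, repeat Step 1 conditionally on the marks, setting $B_{h_j}=0$ unless all children of $h$ are marked. The variables $u_h,b_h$ on marked edges have the same law as before. In Step 2, require of an open block that all children at its $k$ vertices be marked. This multiplies its probability by at least $\ex^{-2q\eps k}$, so the lower bound $4\gamma^{-k}m(h,h')$ still holds for large $k$. Step 3 gives $\E\Tr X_e^{(n)}(z)\geq c>0$, uniformly in $z$ and in the multiples $n$ of $k$. The weak convergence used for (\ref{lsc}), restricted to arbitrary Borel sets of $z$, yields $\E\Tr X_e(z)\geq c$ for almost every $z$.

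In the proof of Proposition \ref{dich}, the zero-one law at fixed $z$ and the passage from children to parent only require the phases to be independent with absolutely continuous laws. Hence, for every edge $h$, the matrix $g_h(z)$ is almost surely not unitary for almost every $z$. This property does not involve $\zeta_h$. The last step of that proof then shows that $\mu_h$ is absolutely continuous for Haar almost every $\zeta_h$, and thus almost surely. \ep

\end{document}
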